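\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs,booktabs,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ove}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
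\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{pro}[theorem]{Problem}

\title{From genus bounds to Kobayashi hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in any smooth projective family, the negativity condition by which the method of Clemens, Ein and Voisin establishes algebraic hyperbolicity implies Kobayashi hyperbolicity for almost every fiber. It follows that, in an arbitrary smooth projective variety, almost every complete intersection of dimension $m\geq 2$ whose degrees satisfy $\sum(d_i-1)\geq\max\{4,2m-1\}$ is Kobayashi hyperbolic. In projective space the bound is sharp for every multidegree. The proof constructs an algebraic foliation from the Harder--Narasimhan filtration along an entire curve, and applies a quantitative Sard theorem to algebraic approximations of its leaves.
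\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A complex projective manifold $X$ is \emph{Kobayashi hyperbolic} if and only if it contains no entire curve, that is, no nonconstant holomorphic image of $\bC$ \cite{Br78}. Such a manifold is \emph{algebraically hyperbolic}: its curves satisfy $2g(C)-2\geq\epsilon\deg C$ for some $\epsilon>0$. Demailly \cite{Dem97}, who proved this implication, conjectured the converse.

The two properties have been studied by different methods. Sharp genus bounds come from deforming a curve together with the variety that contains it. An entire curve has no finite dimensional moduli space, and there is no evident reason for it to deform at all.

\subsection{Hyperbolicity in families}
Let $\sX\to B$ be a smooth projective family with connected fibers over a smooth variety of dimension $N$, and let $H$ be a relatively very ample line bundle. We consider the following condition on a fiber $X_b$.
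\begin{itemize}
\item[$(*)$] There is $\epsilon>0$ such that, for every morphism $g\colon C\to X_b$ from a smooth projective curve and every subbundle $\cY\subseteq g^*T_{\sX}$ of rank greater than $N$,
\[
\deg\cY\ \leq\ -\epsilon\deg g^*H.
\]
\end{itemize}
A curve in a very general fiber moves in a family that is \'etale over $B$. The tangent bundle of that family has rank $N+1$ and degree $2-2g(C)$ on the curve. Hence a very general fiber satisfying $(*)$ is algebraically hyperbolic. This is the mechanism of the genus bounds of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}.

\begin{pro}
Does the same condition exclude entire curves?
\end{pro}

Our main theorem gives a positive answer outside a set of parameters of measure zero. It imposes no condition on the dimension or on the family.

\begin{theorem}\label{thm:transfer}
There is a Lebesgue null set $\mathfrak N\subseteq B$ such that every fiber $X_b$ with $b\notin\mathfrak N$ that satisfies $(*)$ is Kobayashi hyperbolic. If $B$ is open in $\bC^N$, then moreover $\mathfrak N\cap\bR^N$ is a null set in $\bR^N$.
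\end{theorem}

We verify $(*)$ for complete intersections in an arbitrary ambient variety.

\begin{theorem}\label{thm:ci}
Let $Y$ be a smooth projective variety and $H$ a very ample line bundle on $Y$. Let $d_1,\dots,d_c$ be positive integers such that $m\coloneqq\dim Y-c\geq2$ and
\[
\sum_{i=1}^c(d_i-1)\ \geq\ \max\{4,\,2m-1\}.
\]
Then the intersection of almost every tuple of divisors in $|d_1H|\times\dots\times|d_cH|$ is Kobayashi hyperbolic.
\end{theorem}

In particular, almost every member of $|dH|$ is hyperbolic if $n=\dim Y\geq4$ and $d\geq2n-2$. For $Y=\bP^n$ this is the optimal degree in Kobayashi's conjecture, and its first case is the sextic threefold. In projective space one obtains a complete classification.

\begin{cor}\label{cor:class}
For complete intersections of dimension at least two and fixed degrees $d_i\geq2$ in $\bP^n$, the following are equivalent:
\begin{enumerate}
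\item almost every one is Kobayashi hyperbolic;
\item some smooth one is algebraically hyperbolic;
\item a general one is of general type and contains no line.
\end{enumerate}
In this case the hyperbolic ones have density one among those with integer coefficients, ordered by height.
\end{cor}

Hyperbolicity is open in the Euclidean topology \cite{Br78}, so the exceptional sets in Theorem~\ref{thm:ci} are closed and nowhere dense. We do not prove that they lie in a countable union of proper subvarieties.

\subsection{Sketch of the proof}
Let $f\colon\bC\to X=X_b$ be an entire curve with bounded derivative. Nevanlinna theory assigns a degree to every algebraic vector bundle on the Zariski closure of a jet lift of $f$. Let $W\subseteq f^*\Omega_X$ be the part of the Harder--Narasimhan filtration with positive slopes. If $f$ deformed with $X$ in a controlled way, then $W$ would lift to $f^*\Omega_{\sX}$, and $(*)$ would give a contradiction. We construct such a lift without deforming $f$.

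\smallskip
First we show that $W$ is conormal to an algebraic foliation tangent to a lift of $f$. By a count of jet differentials, the directions in which the derivatives of $f$ are algebraically free have cotangent degree at most zero. Since $X$ has no rational curves, an algebraization argument shows that negative slopes cannot compensate for positive ones. The derivatives of $W$ therefore span a finite dimensional space, which yields the foliation.

\smallskip
The leaves depend on finitely many parameters. On a disc of characteristic $T$, the leaf containing $f$ is extremely close to an algebraic variety whose degree is polynomial in $T$. A quantitative Sard theorem shows that, for almost every $b$, this variety moves with $b$ at polynomially bounded speed. Its velocity gives an almost holomorphic lift of $W$ of norm $T^{O(1)}$. Condition $(*)$ and Jensen's formula force any such lift to be exponentially large.

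\smallskip
Finally, we verify $(*)$ for complete intersections. Only the extremal degree in $\bP^n$ is delicate. There one meets the scrolls of lines and of planes that occur in the work of Lou and Zhao \cite{LZ26}.

\subsection{History and prior work}
The table lists the closest results.

\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}p{0.27\textwidth}p{0.67\textwidth}@{}}
\toprule
Reference & Result\\
\midrule
\cite{Voi96,CR04,Pac04}, \cite{CR19,Yeong25} & sharp algebraic hyperbolicity of very general hypersurfaces in $\bP^n$, apart from the sextic threefold.\\
\cite{LZ26} & algebraic hyperbolicity of the very general sextic threefold.\\
\cite{GB26} & algebraic hyperbolicity of very general complete intersections in $\bP^n$, in the range of Theorem~\ref{thm:ci}.\\
\cite{Siu15,Bro17,BK24} & Kobayashi hyperbolicity of general hypersurfaces of large degree, with a bound of order $n^4$.\\
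\cite{GHXa} & Kobayashi hyperbolicity of almost every $X_d\subseteq\bP^n$ for $d\geq2n-2$ and $n$ large. A companion paper, described in \S1.7 there, reaches $n\geq13$.\\
\cite{GHXb} & the Green--Griffiths--Lang conjecture for surfaces, and hyperbolicity of general surfaces of degree at least $5$ in $\bP^3$.\\
Theorem~\ref{thm:ci} & Kobayashi hyperbolicity almost everywhere, in all dimensions, codimensions and ambient varieties.\\
\bottomrule
\end{tabular}
\end{center}

The idea of extracting first order variations from a set of equations of positive measure is due to Guo, Hou and Xie \cite{GHXa}. They approximate discs by polynomial maps. The number of coefficients grows with $T$, and the resulting exponential loss is absorbed by discarding many directions in $B$. Our parameter spaces have bounded dimension, so the loss is polynomial and no direction is discarded.

Foliations on the Zariski closure of a jet lift were used for surfaces in \cite{McQ98,GHXb}. The principle that algebraically free derivatives force a nonpositive degree appears for surfaces in \cite{GHXc}. It rests on Demailly's averaging over jet orders \cite{Dem11}; the concentration of the row degrees of a typical monomial is credited in \cite{GHXc} to work of OpenAI on Witt jets. The algebraization in Proposition~\ref{prop:no-negative} follows Bost \cite{Bos01} and Bogomolov--McQuillan \cite{BM16}, and Lemma~\ref{lem:sard} is in the spirit of Yomdin \cite{Yom83}. The scrolls of Section~\ref{sec:ci} come from \cite{CR04,CR19,LZ26}.

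\subsection*{Conventions and notation}
\begin{itemize}
\item Varieties are complex unless another field is named.
\item We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes. Lists of slopes are taken with multiplicity.
\item We write $\Delta_r=\{|z|<r\}$. The exponential function is always written $\exp$, and $e$ denotes an integer.
\item In estimates, $C$ is a constant that may change from line to line.
\end{itemize}

\section{Preliminaries}

\subsection{Slopes along an entire curve}\label{sec:slopes}
In this section and the next, $X$ is a projective manifold without rational curves, $H$ is very ample, and $f\colon\bC\to X$ is an entire curve. Let $T=T(r)$ be its characteristic function with respect to $H$. As $f$ is not rational, $\log r=o(T)$. By Borel's growth lemma, we may fix a sequence $r\to\infty$ along which $T(r+r/T)\leq2T$. Limits are taken along a nonprincipal ultrafilter on this sequence.

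Let $u=(u_j)$ be affine coordinates of $f$ in the projective embedding, put $\partial=d/dz$, and consider the fields of meromorphic functions
\[
K_l\coloneqq\bC(z,u,\partial u,\dots,\partial^lu),\qquad K\coloneqq\bigcup_lK_l.
\]
For $h\in K^\times$ and $\theta<1$, the lemma on the logarithmic derivative with two radii gives
\begin{equation}\label{eq:ldl}
T_h(r+\theta r/T)=O(T),\qquad m(r,\partial h/h)=o(T).
\end{equation}

A \emph{model} is a smooth projective variety $Z$ with an embedding $\bC(Z)\subseteq K$. It carries a Zariski dense curve $f_Z\colon\bC\to Z$. A model is \emph{higher} than $Z$ if it has a compatible morphism to $Z$. For a line bundle $L$ on $Z$, put
\[
\deg L\coloneqq\lim T_{f_Z,L}(r)/T(r).
\]
This is additive and compatible with pullback, and $\deg H=1$. It is nonnegative on effective divisors by the first main theorem, so it is given by a movable curve class on each model. An effective divisor of degree zero is called \emph{null}.

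A \emph{bundle} is a vector bundle on some model, up to pullback. Its generic fiber is a $K$-vector space, and every subspace comes from a subbundle on a higher model. A $K$-linear map $E\to F$ between generic fibers is \emph{bounded} if, on some model, it extends to a morphism $E\to F(D)$ with $D$ null. The induced maps on subquotients are then bounded. A bounded bijection satisfies $\deg E\leq\deg F$. Hence a bounded map vanishes whenever $\mu_{\min}(E)>\mu_{\max}(F)$.

\begin{lemma}\label{lem:HN}
Every bundle has a Harder--Narasimhan filtration, and
\[
\mu_{\max}(E\otimes F)=\mu_{\max}(E)+\mu_{\max}(F).
\]
\end{lemma}

\begin{proof}
The supremum $\mu$ of the slopes of subspaces of $E$ is finite, because $E$ embeds in a sum of line bundles. Let $\rho$ be the largest rank in which $\mu$ is approached. If $E'$ and $E''$ have rank $\rho$ and slopes close to $\mu$, then $E'+E''$ has slope close to $\mu$, since
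\[
\deg(E'+E'')\geq\deg E'+\deg E''-\deg(E'\cap E'').
\]
Thus $E'=E''$, and $\mu$ is attained. The filtration is now constructed as usual. The formula holds on each model by \cite[Theorem~4.2]{GKP16}, and we take the supremum over models.
\end{proof}

\subsection{Differential forms}
Put $\Omega\coloneqq\Omega_{K/\bC}$. Let $\iota$ denote contraction with $\partial$, and let $\partial=\iota d+d\iota$ act on $\Omega$ as the Lie derivative. For subspaces $U'\subseteq U\subseteq\Omega_Z\otimes K$, we write $(U/U')_Z$ for the corresponding subquotient of the bundle $\Omega_Z$. If $Z'$ is higher than $Z$, then the identity $(U/U')_Z\to(U/U')_{Z'}$ is bounded. Thus degrees and minimal slopes do not decrease on higher models.

\begin{lemma}\label{lem:bounded}
Let $Z$ be a model.
\begin{enumerate}
\item The map $\iota\colon\Omega_Z\to\cO$ is bounded.
\item For a subspace $E$ of the trivial bundle $K^n$, the map $d\colon E\to(K^n/E)\otimes\Omega_{Z'}$ is bounded if $Z'$ is high enough.
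\item For $U\subseteq\Omega_Z\otimes K$, the $K$-linear maps
\[
d\colon U_Z\longrightarrow\textstyle\bigwedge^2(\Omega_{Z'}/U),\qquad\partial\colon U_Z\longrightarrow\Omega_{Z'}/U
\]
are bounded if $Z'$ is high enough. If $U$ and $\iota|_U$ are defined over $\bC(Z)$, then $Z'$ can be taken birational to $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a higher model, the fractional ideal $\cO+\iota(\Omega_Z)$ equals $\cO(D)$ for an effective divisor $D$. The curve misses $D$ because $f_Z'$ is holomorphic. Its proximity to $D$ is, up to a constant, the mean of $\log^+\|f_Z'\|$, which is $o(T)$ by \eqref{eq:ldl}. This proves (1). The map in (2) is the second fundamental form of a subbundle.

For (3), choose $Z'$ such that $U$ is a subbundle of the pullback of $\Omega_Z$ and $\cO+\iota(U)=\cO(D)$. Then $D$ is null by (1). A local section $\omega$ of $U$ is a regular form on $Z'$. Hence $d\omega$ is regular, and the poles of $d\iota\omega$ are bounded by $2D$. It remains to apply (1) for $Z'$ to $\iota d\omega$.
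\end{proof}

\subsection{Jets, foliations and toroidal morphisms}
We use three known results. Let $E_{k,w}$ be the Green--Griffiths bundle of jet differentials of order $k$ and weight $w$.

\begin{theorem}[{\cite[Corollary~2.38]{Dem11}}]\label{thm:Dem}
Let $Z$ be a projective manifold of dimension $n$ and $A$ an ample $\bQ$-divisor. Put $\lambda=\frac{w}{kn}(1+\frac12+\dots+\frac1k)$. There is $c_0>0$ such that, for every large $k$ and all sufficiently large and divisible $w$,
\[
h^0\bigl(Z,E_{k,w}\otimes\cO(\lambda(A-K_Z))\bigr)\ \geq\ c_0\lambda^n\rk E_{k,w}.
\]
\end{theorem}

\begin{theorem}[{\cite{CP19}}]\label{thm:CP}
If the canonical class of a foliation on a projective manifold is not pseudoeffective, then a rational curve tangent to the foliation passes through a general point.
\end{theorem}

\begin{theorem}[{\cite[Theorem~2.1]{AK00}}]\label{thm:AK}
A surjective morphism of projective varieties with geometrically integral generic fiber is birational to a toroidal morphism between smooth projective varieties with simple normal crossing boundaries.
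\end{theorem}

\subsection{A quantitative Sard theorem}
The \emph{shape} of a first order formula over $\bR$ means its logical structure and its numbers of variables and polynomials.

\begin{lemma}\label{lem:sard}
Fix a shape and a bounded box in $\bR^a\times\bR^{a'}$. There is a constant $C$ with the following property. Let $S$ be a subset of the box, defined by a formula of this shape with polynomials of degree at most $D$, where $D\geq2$. Let $L\geq1$. Then, outside a subset of $\bR^a$ of measure at most $D^C/L$, every coordinate vector of $\bR^a$ lifts, at \emph{every} point of the fiber of $S$, to a vector of length at most $L$ in the tangent cone of $S$.
\end{lemma}

\begin{proof}
The set $S_i\subseteq S$ where the $i$-th coordinate vector has no such lift is defined by a formula of fixed shape. Quantifier elimination and cylindrical decomposition have polynomial complexity when the number of variables is fixed \cite[Chapters~11 and~14]{BPR06}. Hence the projection of $S_i$ onto its image $A_i\subseteq\bR^a$ has a section $\gamma$ described by $D^{O(1)}$ polynomials of degree $D^{O(1)}$. On a line parallel to the $i$-th axis, each coordinate of $\gamma$ is bounded and has $D^{O(1)}$ intervals of monotonicity. Thus $\int_{A_i}|\partial_i\gamma|\leq D^{O(1)}$. Wherever $\partial_i\gamma$ exists, it is a lift in the tangent cone, so its length exceeds $L$.
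\end{proof}

\section{The foliation attached to an entire curve}\label{sec:foliation}

We keep the notation of Section~\ref{sec:slopes} and put $\Omega_l\coloneqq\Omega_{K_l/\bC}\otimes K\subseteq\Omega$. The goal of this section is the following statement.

\begin{theorem}\label{thm:foliation}
Let $W$ be a subspace of the pullback of $\Omega_X$ with $\mu_{\min}(W)>0$. There are a model $Z\to X$ and an algebraic foliation $\cG$ on $Z$ such that $f_Z$ is tangent to $\cG$ and $W$ annihilates the image of $\cG$ in $T_X$.
\end{theorem}

\subsection{Absence of negative slopes}

\begin{prop}\label{prop:no-negative}
For every $a>0$, there are a model $Z$ and a subspace $U\supseteq\Omega_0$ with $\mu_{\min}(U_Z)>-a$.
\end{prop}

\begin{proof}
The subspaces $U$ with $\mu_{\min}(U_Z)>-a$ for some $Z$ are closed under finite sums. Let $\cU$ be their union; it contains $dz$. Let $\ove\Omega_Z$ be the image of $\Omega_Z$ in $\Omega/\cU$, viewed as a quotient bundle. Then
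\begin{equation}\label{eq:neg}
\mu_{\max}(\ove\Omega_Z)\leq-a\qquad\text{for every }Z.
\end{equation}
Indeed, suppose that a nonzero subspace of $\ove\Omega_Z$ has minimal slope greater than $-a$. Adding to its preimage a subspace $U$ as above that contains $\cU\cap(\Omega_Z\otimes K)$, we see that the preimage lies in $\cU$, which is absurd.

By \eqref{eq:neg} and Lemmas~\ref{lem:HN} and~\ref{lem:bounded}(3), one has $d\cU\subseteq\cU\wedge\Omega$. Hence the derivations of $K$ that annihilate $\cU$ form a Lie algebra $\cP$. Let $k\subseteq K$ be its field of constants.

Let $Q\subseteq\Omega/\cU$ be the span of the $du_j$, and suppose that $\rho\coloneqq\dim Q>0$. Choose $x_1,\dots,x_\rho$ among the $u_j$ whose differentials form a basis of $Q$, and $\xi_i\in\cP$ with $\xi_ix_j=\delta_{ij}$. Let $\Pi\subseteq\cP$ be the annihilator of $Q$. The brackets $[\xi_i,\xi_j]$ and $[\Pi,\xi_i]$ lie in $\Pi$. Thus the $\xi_i$ preserve the field of constants of $\Pi$, which contains $\bC(u)$, and they commute on it.

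\smallskip\noindent
\emph{Step 1: $k(u)$ has transcendence degree $\rho$ over $k$.}
Let $h_1,\dots,h_n$ be monomials of degree at most $e$ in $u$ that are linearly independent over $k$, and put
\[
E_j\coloneqq\Bigl\{(c_i)\in K^n\ \Bigm|\ \sum_ic_i\,\xi^Ih_i=0\text{ for }|I|<j\Bigr\}.
\]
The intersection of the $E_j$ is stable under $\cP$. It is therefore defined over $k$, and so is zero. The quotient $E_0/E_1$ has a bounded injection into $\cO(eH)$. For $j\geq1$, differentiating the equations of $E_j$ shows that the map of Lemma~\ref{lem:bounded}(2) induces a bounded injection
\[
E_j/E_{j+1}\ \longrightarrow\ (E_{j-1}/E_j)\otimes\ove\Omega_{Z'}.
\]
By \eqref{eq:neg}, $\mu_{\max}(E_j/E_{j+1})\leq e-ja$. The degrees of these quotients add up to zero, so those with $j\leq2e/a$ have total rank at least $n/2$. Counting multi-indices gives $n\leq2(1+2e/a)^\rho$. Hence the transcendence degree is at most $\rho$. Equality holds because the $x_i$ are algebraically independent over $k$.

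\smallskip\noindent
\emph{Step 2: the degree of $Q$.}
Choose a finitely generated subfield $k_1\subseteq k$ over $\bC$, algebraically closed in $k_1(u)$, over which $k_1(u)$ has transcendence degree $\rho$. By Theorem~\ref{thm:AK}, this extension comes from a toroidal morphism $\varphi\colon S\to S_1$ of models. Let $D_1$ be the boundary of $S_1$ and let $D\coloneqq(\varphi^*D_1)_{\mathrm{red}}$. Toroidal morphisms are logarithmically smooth, so
\[
R\coloneqq\Omega_S(\log D)\big/\varphi^*\Omega_{S_1}(\log D_1)
\]
is locally free of rank $\rho$. Its determinant exceeds the canonical class of the foliation by fibers by an effective divisor. A general fiber is birational to a subvariety of $X$, hence is not uniruled. Theorem~\ref{thm:CP} gives $\deg R\geq0$.

The natural map from $R$ to $Q$ is bijective on generic fibers. We bound its poles. Cover $S$ by finitely many open sets on which the components of $D$ have equations $y_i$ and $\varphi^*D_1$ has an equation $t\in k_1$. Fix an integer $q_0$. Take a model $Z\to S$ on which all the functions $y_i^q/t^p$ with $0\leq p\leq q\leq q_0$ are morphisms to $\bP^1$.

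Let $v$ be a divisorial valuation of a higher model, centered in one of the open sets, with $v(y_i)>0$. Since $v(y_i)\leq v(t)$, Dirichlet's theorem gives such a function $h=y_i^q/t^p$ with $q\geq1$ and $|v(h)|\leq v(t)/q_0$. In $\ove\Omega_Z$ one has $q\,dy_i/y_i=dh/h$, and this has a pole of order at most $|v(h)|$. Thus the poles of $R\to\ove\Omega_Z$ are bounded by $\varphi^*D_1/q_0$. The subbundle $Q\subseteq\ove\Omega_Z$ therefore satisfies
\[
\deg Q\ \geq\ -\frac{\rho}{q_0}\deg\varphi^*D_1.
\]
For large $q_0$, this contradicts \eqref{eq:neg}. Hence $Q=0$ and $\Omega_0\subseteq\cU$.
\end{proof}

\subsection{Free derivatives}
Put $\gr_l\coloneqq\Omega_l/\Omega_{l-1}$. The $K$-linear maps $\partial\colon\gr_l\to\gr_{l+1}$ are surjective. Hence they are bijective for all $l\geq l_0$, for some $l_0\geq1$. Let $\nu$ be the common dimension of these $\gr_l$.

\begin{prop}\label{prop:free}
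If $l\geq l_0$ and $\bC(Z)=K_l$, then $\deg(\gr_l)_Z\leq0$.
\end{prop}

\begin{proof}
After blowing up, we may assume that $z$ is a morphism to $\bP^1$. The space of contact forms $\cC\coloneqq\Omega_{l-1}\cap\ker\iota$ is defined over $K_l$. The line $\Omega_{l-1}/\cC$ has the bounded section $dz$, so its degree is nonnegative. It suffices to prove that $\deg K_Z\leq\deg\cC_Z$.

Put $n=\dim Z$, and let $\omega_1,\dots,\omega_c$ be a basis of $\cC$ over $K_l$. Complete it to a basis $\omega_1,\dots,\omega_n$ of $\Omega_l$ by $dx_0,\dots,dx_\nu$, where $x_0=z$ and $x_i\in K_l$. Since $l\geq l_0$, the functions $\partial^jx_i$ with $i,j\geq1$ are algebraically independent over $K_l$.

\smallskip\noindent
\emph{Step 1: a filtration of $E_{k,w}$.}
The ordered basis defines a full flag of subbundles of $\Omega_Z$ over an open set $Z^\circ$ whose complement has codimension at least two. Its quotients extend to line bundles $L_1,\dots,L_n$ on $Z$. A frame $(\omega_i)$ adapted to the flag gives coordinates on $k$-jets of arcs $\gamma$, namely
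\[
\theta_{ij}\coloneqq\bigl(\omega_i(\gamma')\bigr)^{(j-1)},\qquad1\leq i\leq n,\quad1\leq j\leq k,
\]
of weight $j$. We call $\theta_{ij}$ a \emph{contact variable} if $i\leq c$, and a \emph{free variable} otherwise. For a monomial $\prod\theta_{ij}^{a_{ij}}$, put
\[
a_i\coloneqq\sum_ja_{ij},\qquad m_j\coloneqq\sum_{i\leq c}a_{ij}.
\]
The \emph{leading monomial} of a polynomial is selected by the following rules, applied in order:
\begin{enumerate}
\item minimize $\sum_jm_j$;
\item maximize $(m_k,\dots,m_1)$ lexicographically;
\item maximize the exponents of the contact variables lexicographically;
\item do the same for the free variables.
\end{enumerate}
In (3) and (4), a variable with lexicographically larger $(j,i)$ has priority.

A change of adapted frame multiplies $\theta_{ij}$ by a unit. It also adds multiples of variables $\theta_{i'j}$ with $i'<i$, and products of variables of order less than $j$. If $i\leq c$, every added term contains a contact variable. Hence these rules define a filtration of $E_{k,w}|_{Z^\circ}$ whose quotients are the line bundles $\bigotimes_iL_i^{a_i}$, one for each monomial of weight $w$.

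\smallskip\noindent
\emph{Step 2: a section with balanced leading monomial.}
Fix an ample $\bQ$-divisor $A$ and $\delta>0$, and let $\lambda$ be as in Theorem~\ref{thm:Dem}. The quotient attached to a monomial, twisted by $\lambda(A-K_Z)$, has at most $C(\lambda+\sum a_i)^n$ independent sections on $Z^\circ$. Here $C$ does not depend on $k$ or $w$.

Choose a monomial of weight $w$ uniformly at random. As $w\to\infty$, the point $(ja_{ij}/w)$ becomes uniformly distributed on the standard simplex in $\bR^{kn}$. Its coordinates have mean $1/(kn)$, variance at most $1/(kn)^2$, negative covariances, and $L^p$-norm at most $p/(kn)$. In the limit, $a_i/\lambda$ therefore has mean $1$, variance $O(1/\log^2k)$, and $L^{2n}$-norm at most $2n$.

By the inequalities of Chebyshev and Cauchy--Schwarz, for large $k$ the monomials with $|a_i-\lambda|>\delta\lambda$ for some $i$ account for fewer than $c_0\lambda^n\rk E_{k,w}$ sections. Theorem~\ref{thm:Dem} thus gives a section $P$ of $E_{k,w}\otimes\cO(\lambda(A-K_Z))$ whose leading monomial satisfies
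\begin{equation}\label{eq:balanced}
|a_i-\lambda|\leq\delta\lambda\qquad\text{for all }i.
\end{equation}

\smallskip\noindent
\emph{Step 3: evaluation.}
In the rational frame chosen at the start, write $P=\sum_bP_b\theta^b$. Here $\theta^b$ runs over monomials in the contact variables, and $P_b$ is a polynomial over $K_l$ in the $x_i^{(j)}$. Let $\theta^a$ be the contact part of the leading monomial.

For $g\in\bC[z]$, the derivation $g\partial$ defines a $K$-valued jet $\mathbf j$ of $Z$, at which all contact variables vanish. We can choose $g$ with $P_a(\mathbf j)\neq0$. Indeed, if $g\neq0$, the $(g\partial)^jx_i$ with $i,j\geq1$ are algebraically independent over $K_l$. Moreover, the values of the polynomials $(g\partial)^jz$, $1\leq j\leq k$, at a given point of $\bC$ can be chosen generically.

Cover $Z$ by finitely many charts with \'etale coordinates $y$, and expand $P$ at $\mathbf j$ in the increments $\dot y^{(1)},\dots,\dot y^{(k)}$ of the jet coordinates. By repeated use of Lemma~\ref{lem:bounded}(1), on a high model the coefficients have poles only along a null divisor. The differential of $\theta_{ij}$ is $\omega_i(\dot y^{(j)})$ plus terms in increments of lower order. Let $(m_j)$ be the multidegree of $\theta^a$. By rules (1) and (2), the component of the expansion with this multidegree is
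\[
\sum_bP_b(\mathbf j)\prod_{i,j}\omega_i(\dot y^{(j)})^{b_{ij}},
\]
where $b$ runs over the exponents of multidegree $(m_j)$. This tensor does not depend on the chart. It is therefore a bounded section of
\[
\textstyle\bigotimes_j\operatorname{Sym}^{m_j}\cC_Z\otimes\cO(\lambda(A-K_Z)).
\]
On a higher model, the flag in $\cC_Z$ consists of subbundles, with line bundle quotients $\cL_1,\dots,\cL_c$. By rule (3), $P_a(\mathbf j)$ defines a nonzero bounded section of $\bigotimes_{i\leq c}\cL_i^{a_i}\otimes\cO(\lambda(A-K_Z))$. So this line bundle has nonnegative degree, and \eqref{eq:balanced} gives
\[
\deg K_Z\ \leq\ \deg\cC_Z+\deg A+\delta\sum_i|\deg\cL_i|.
\]
Let $A$ and $\delta$ tend to zero.
\end{proof}

\subsection{Construction of the foliation}
For a subspace $U\subseteq\Omega$, put $U^{(i)}\coloneqq U+\partial U+\dots+\partial^iU$. By Lemma~\ref{lem:bounded}(3), $U^{(i+1)}/U^{(i)}$ is the image of $U^{(i)}$ under a bounded map. Hence, for each $i$ and every high enough $Z'$,
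\begin{equation}\label{eq:prolong}
\mu_{\min}\bigl(U^{(i)}_{Z'}\bigr)\ \geq\ \mu_{\min}(U_Z).
\end{equation}

\begin{lemma}\label{lem:torsion}
If $\mu\coloneqq\mu_{\min}(E_Z)>0$ for a subspace $E\subseteq\Omega$, then $\bigcup_iE^{(i)}$ is finite dimensional.
\end{lemma}

\begin{proof}
First, $\deg(\gr_l)_Z\leq0$ for $l\geq l_0$ and every model with $\bC(Z)\supseteq K_l$. To see this, we may assume that $\bC(Z)=K_{l'}$ with $l'\geq l$. The last assertion of Lemma~\ref{lem:bounded}(3), applied to $\Omega_l,\dots,\Omega_{l'-1}$, gives a bounded bijection $(\gr_l)_Z\to(\gr_{l'})_{Z'}$ with $Z'$ birational to $Z$. Now apply Proposition~\ref{prop:free}.

Each $\gr_l$ is also a bounded image of $\Omega_0$, taken on a fixed model. On high models its minimal slope is therefore bounded below independently of $l$. Consequently $\mu_{\max}(\gr_l)\leq C_0$ for all $l\geq l_0$, with a fixed $C_0\geq0$.

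Choose $a>0$ with $a\nu<\mu$. By Proposition~\ref{prop:no-negative}, there is a subspace $U\supseteq\Omega_0+E$ whose minimal slope exceeds $-a$ on some model. Say $U\subseteq\Omega_j$. Then $\Omega_i\subseteq U^{(i)}\subseteq\Omega_{i+j}$. For $i\geq l_0$, it follows that on high models
\[
\deg\bigl(U^{(i)}/\Omega_{l_0}\bigr)\ \leq\ j\nu C_0.
\]
If the lemma fails, then $\dim E^{(i)}\geq i$ for all $i$. Apply \eqref{eq:prolong} to the image of $E^{(i)}$ in $U^{(i)}/\Omega_{l_0}$ and to the quotient by this image. On high models we obtain
\[
\deg\bigl(U^{(i)}/\Omega_{l_0}\bigr)\ \geq\ \mu(i-\dim\Omega_{l_0})-a\nu(i+j).
\]
The two bounds are incompatible for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:foliation}]
Let $E$ be the image of $W$ in $\Omega$. It is zero or has positive minimal slope. The space $\cT\coloneqq\bigcup_iE^{(i)}$ is stable under $\partial$, and is finite dimensional by Lemma~\ref{lem:torsion}. By \eqref{eq:prolong} and Lemma~\ref{lem:bounded}(1), it is annihilated by $\iota$. Choose $l$ such that $\cT$ has a basis in $\Omega_{K_{l-1}/\bC}$, and let $Z\to X$ be a model of $K_l$.

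Consider the rational vector fields $\xi$ on $Z$ whose restriction to $K_{l-1}$ is either $0$ or $\partial$. They span a distribution tangent to $f_Z$, and they annihilate $\cT$. For a basis element $\omega$, the Lie derivative $L_\xi\omega$ is $0$ or $\partial\omega$, so it lies in $\cT$. Hence all iterated brackets of these vector fields annihilate $\cT$. They span the required foliation.
\end{proof}

\section{Deformation of the leaves}\label{sec:deformation}

We return to the family $\sX\to B$. After shrinking $B$, we may assume that $B$ is affine with \'etale coordinates $b_1,\dots,b_N$, and that $\sX\subseteq B\times\bP$ for a projective space $\bP$. Tangent vectors are measured using these coordinates and the Fubini--Study metric. Fix a countable algebraically closed field $k\subseteq\bC$ over which all of this is defined.

\subsection{Algebraic approximation}
A \emph{foliated chart} consists of the following data, defined over $k$:
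\begin{enumerate}
\item a smooth irreducible affine variety $\sZ\subseteq\bC^q$;
\item a morphism $(b,u)\colon\sZ\to\sX$, where $u=(u_j)$ takes values in a standard affine chart of $\bP$;
\item regular functions $x_1,\dots,x_\kappa$, with $\kappa\geq1$, and commuting regular vector fields $D_1,\dots,D_\kappa$, tangent to the fibers over $B$, such that $D_ix_j=\delta_{ij}$.
\end{enumerate}
There are countably many foliated charts. Fix one. For a large integer $e$, put
\[
s\coloneqq\lfloor e^{1+1/\kappa}\rfloor,\qquad\eta\coloneqq\exp\bigl(-e^{1/(2\kappa)}\bigr).
\]
For each $j$, choose a nonzero polynomial $P_j(y;x,u_j)$, with coefficients regular in $y\in\sZ$ and defined over $k$, of degree at most $e$ in each of the $\kappa+1$ variables $(x,u_j)$, such that
\begin{equation}\label{eq:vanishing}
D^I\bigl[P_j(y;x(w),u_j(w))\bigr]_{w=y}=0\qquad\text{for }|I|<s\text{ and all }y.
\end{equation}
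This is a linear system of at most $s^\kappa$ equations in $(e+1)^{\kappa+1}$ unknowns. By Cramer's rule, it has a nonzero solution of degree $e^{O(1)}$ in $y$. Since $s>\kappa e$, the solution involves $u_j$.

Let $y\in\sZ$ be generic over $k$. We call $x\in\bC^\kappa$ \emph{regular} if neither the leading coefficients of the $P_j$ in $u_j$ nor the discriminants of their squarefree parts vanish at $(y,x)$. This excludes a hypersurface of degree $e^{O(1)}$. If $x$ is regular, the roots of each $P_j$ are holomorphic functions on $\sZ\times\bC^\kappa$ near $(y,x)$. A \emph{sheet} at $x$ is a tuple $\varphi=(\varphi_j)$ of such roots.

A \emph{mark} consists of a regular point $x$, two sheets $\varphi,\varphi'$ at $x$, possibly equal, and a point $u$ of the affine part of $X_{b(y)}$, such that
\[
|\varphi(y,x)-u|\leq\eta,\qquad|\varphi'(y,x)-u|\leq\eta.
\]

\begin{prop}\label{prop:velocity}
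The following holds for almost every $b\in B$, and also for almost every real $b$ if $B$ is open in $\bC^N$. For every foliated chart and every $k$-generic point $y$ over $b$, there is a constant $C$ such that, for all large $e$ and with $L\coloneqq e^C$, there are $v_1,\dots,v_N\in T_y\sZ$ with this property. For every mark $(x,\varphi,\varphi',u)$ and every $\beta$, there are
\begin{itemize}
\item a vector $\dot x\in\bC^\kappa$ with $|\dot x|\leq L(1+|x|^2)$, and
\item a tangent vector $(\partial/\partial b_\beta,\dot u)$ to $\sX$ at $(b,u)$, of length at most $L$,
\end{itemize}
such that
\begin{equation}\label{eq:velocity}
|\partial_{v_\beta}\varphi+\partial_x\varphi\cdot\dot x-\dot u|\leq L\eta,\qquad|\partial_{v_\beta}\varphi'+\partial_x\varphi'\cdot\dot x-\dot u|\leq L\eta.
\end{equation}
\end{prop}

\begin{proof}
It suffices to treat one chart, with $y$ in a fixed ball. Consider the set $S$ of tuples consisting of such a point $y$ and $2q+1$ quadruples $(x,\varphi,\varphi',u)$. Here $\varphi$ and $\varphi'$ are tuples of numerical roots of the $P_j(y;x,\cdot)$, both within $\eta$ of $u\in X_{b(y)}$. No genericity or regularity is required. Embed $S$ in a bounded real box by means of $b(y)$, $y$, the images of $x$ and $u$ in projective spaces, and the vectors $(\varphi-u)/\eta$ and $(\varphi'-u)/\eta$.

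The image is defined by a formula whose shape is independent of $e$ and whose degrees are $e^{O(1)}$. Apply Lemma~\ref{lem:sard} to its projection to $\bC^N=\bR^{2N}$, with $L$ a large power of $e$. The exceptional set has measure at most $e^{-2}$. By the Borel--Cantelli lemma, almost every $b$ avoids it for all large $e$. In the real case, apply the lemma to the part of $S$ over $\bR^N$.

Now let $y$ be generic over such a point $b$, and fix $\beta$. Any $2q+1$ marks define a point of $S$, near which the numerical roots are the values of the sheets. A short lift of $\partial/\partial\operatorname{Re}b_\beta$ at this point gives a single vector $v_\beta$, of length at most $L$, that satisfies the conclusion for all these marks, after enlarging $C$. For each mark, the vectors of length at most $L$ that satisfy the conclusion form a compact convex subset of $\bR^{2q}$. By Helly's theorem, these subsets have a common point.
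\end{proof}

Let $\mathfrak N$ be the union of the exceptional set in Proposition~\ref{prop:velocity} and the countably many proper subvarieties of $B$ outside which every curve in a fiber moves in a family dominating $B$.

\subsection{Proof of the transfer theorem}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $b\notin\mathfrak N$. Suppose that $X=X_b$ satisfies $(*)$ and is not hyperbolic. Then $X$ has no rational curves, and Brody's lemma gives an entire curve $f\colon\bC\to X$ with bounded derivative. We use the notation of Section~\ref{sec:slopes}. Constants are independent of the radius $r$, which is taken large in the chosen sequence.

\smallskip\noindent
\emph{Step 1: a negative line bundle.}
By $(*)$, $K_X-\epsilon H$ is nef, so $\deg K_X>0$. Let $W$ be the step of the Harder--Narasimhan filtration of $\Omega_X$ that collects the positive slopes, and put $c=\rk W$. Then $\deg W\geq\deg K_X$. The bounded functional $\iota$ annihilates $W$, so $1\leq c<\dim X$.

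Let $\mathbb G\to X$ be the bundle of $c$-dimensional subspaces of $\Omega_{\sX}|_X$, with Pl\"ucker class $\cO(1)$. Applied to annihilators, $(*)$ says that $\cO(1)+K_X-\epsilon H$ is nef. It is also relatively ample, so $\cO(1)+K_X$ is ample. Fix $p$ such that $p(\cO(1)+K_X)-H$ is globally generated, and fix generating sections. Put
\[
\cL\coloneqq(\det W)^{-p}\otimes\cO(pK_X-H),\qquad\text{so that}\quad\deg\cL\leq-1.
\]
We view $W$ and $\cL$ as Hermitian bundles on $\bC$, with the metric on $W$ induced from $\Omega_X$. A \emph{lift} at $z$ is a linear map $\Theta\colon W_z\to\Omega_{\sX}|_{f(z)}$ whose composition with the restriction to $X$ is the inclusion. The generating sections assign to it, holomorphically, a tuple $\sigma(\Theta)$ of elements of $\cL_z$ with
\begin{equation}\label{eq:certificate}
C^{-1}\ \leq\ \|\sigma(\Theta)\|\ \leq\ C\|\Theta\|^{pc}.
\end{equation}

\smallskip\noindent
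\emph{Step 2: the chart and the scales.}
Apply Theorem~\ref{thm:foliation} to $W$. On an affine open subset of $Z$, choose functions $x_i$ that are coordinates on the leaves, and let $D_i$ be the dual vector fields in $\cG$. These data are defined over a finitely generated extension of $k(b)$. Spreading out over $k$, we obtain a foliated chart $\sZ$ and a meromorphic lift $g$ of $f$ to $\sZ$. The lift is tangent to the leaves and has coordinates in $K$. Since $f_Z$ is Zariski dense, we can fix $z_0$ such that $y\coloneqq g(z_0)$ is generic over $k$.

Choose a $K$-basis $\omega_l=\sum_j\omega_{lj}\,du_j$ of $W$. By construction,
\begin{equation}\label{eq:conormal}
\sum_j\omega_{lj}\cdot(D_iu_j)\circ g=0.
\end{equation}
Fix a finite list of elements of $K$ containing the coordinates of $g$, $x\circ g$, $(x\circ g)'$ and $u\circ g$, the $\omega_{lj}$, and the coordinates of vectors in $T_X$ dual to the $\omega_l$. We abbreviate $x(g(z))$ to $x(z)$. Put $r_j\coloneqq r(1+j/(6T))$ and
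\[
\rho\coloneqq\exp(-T^5),\qquad\Gamma\coloneqq\exp(T^8),\qquad\delta\coloneqq\exp(-T^9),
\]
\[
e\coloneqq\lceil T^{30\kappa}\rceil,\qquad t\coloneqq\lfloor s/T^{10}\rfloor.
\]
Then $t/e\sim T^{20}$ and $\log(1/\eta)\sim T^{15}$. Take $L=T^{O(1)}$ and $v_1,\dots,v_N$ from Proposition~\ref{prop:velocity}.

By \eqref{eq:ldl}, the listed functions have $O(T^2)$ poles in $\Delta_{r_4}$, counted with multiplicity. Let $\Sigma$ be the set of these poles and $\mathfrak b$ their Blaschke product. The Poisson--Jensen formula gives $|\mathfrak bh|\leq\exp(CT^2)$ on $\Delta_{r_3}$ for every listed $h$. On
\[
O\coloneqq\{z\in\Delta_{r_2}\mid\operatorname{dist}(z,\Sigma)\geq\rho\},
\]
both $1/\mathfrak b$ and the listed functions are therefore bounded by $\Gamma$. For $z\in O$, the flows of the $D_i$ parametrize the leaf through $g(z)$ over a ball of radius $\Gamma^{-C}$ about $x(z)$. Let $\psi_z(x)$ be the value of $u$ on this piece of the leaf. The function $\psi_z$ and its first two derivatives are bounded by $\Gamma^C$.

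\smallskip\noindent
\emph{Step 3: the polynomials are small along the leaf.}
Scale $P_j(y;\cdot)$ so that its largest coefficient has modulus one. For $|I|\leq t$, the function $D^IP_j(y;x,u_j)$ is a polynomial on $\sZ$ of degree at most $Ct$, with coefficients bounded by $t^{Ct}$. By \eqref{eq:vanishing}, its pullback by $g$ vanishes at $z_0$ to order at least $s-t$. Clear the poles with $\mathfrak b^{Ct}$ and apply the Schwarz lemma on $\Delta_{r_3}$. For $z\in O$, this gives
\[
\bigl|\bigl(D^IP_j(y;x,u_j)\bigr)(g(z))\bigr|\ \leq\ \Gamma^{Ct}\exp\bigl(-s/(CT)\bigr)\ \leq\ \exp(-t).
\]
Let $\wt\psi_z$ be the Taylor polynomial of degree $t$ of $\psi_z$ at $x(z)$. Cauchy's estimates for the Taylor remainders now show that, for $|x-x(z)|\leq2\delta$,
\begin{equation}\label{eq:small}
|\psi_z(x)-\wt\psi_z(x)|\leq\exp(-t),\qquad|P_j(y;x,\wt\psi_{z,j}(x))|\leq\exp(-t/2).
\end{equation}

\smallskip\noindent
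\emph{Step 4: sheets close to the leaf.}
For each $j$, choose a coefficient $A_j(x)$ of $P_j(y;x,\cdot)$ that itself has a coefficient of modulus one. Let $V_z\subseteq\bC^\kappa$ be the union of the nonregular locus, the zeros of the $A_j$, and the zeros of those $P_j(y;x,\wt\psi_{z,j}(x))$ that do not vanish identically. This is a hypersurface of degree $e^{O(1)}$. Suppose that
\[
|x^0-x(z)|\leq\delta,\qquad\operatorname{dist}(x^0,V_z)\geq\delta^4.
\]
We claim that some sheet $\varphi$ satisfies
\begin{equation}\label{eq:close}
|\varphi(y,x)-\psi_z(x)|+|\partial_x\varphi(y,x)-\partial_x\psi_z(x)|\leq\eta\qquad\text{for }|x-x^0|\leq\delta^{9/2}.
\end{equation}

Factoring $A_j$ on lines through $x^0$ gives $|A_j(x^0)|\geq(\delta^4/\Gamma)^{Ce}$. The Mahler measure of $P_j(y;x^0,\cdot)$ is at least $2^{-e}|A_j(x^0)|$. By \eqref{eq:small}, one of its at most $e$ roots lies within $C\Gamma\exp(-t/(3e))\leq\eta^2$ of $\wt\psi_{z,j}(x^0)$. Let $\varphi_j$ be this root, continued over the ball of radius $\delta^4$.

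The difference $h=\varphi_j(y,\cdot)-\wt\psi_{z,j}$ is identically zero or has no zero in the ball. On each complex line it is algebraic of degree $e^{O(1)}$, so it is constant or takes each value at most $e^{O(1)}$ times. If $h\neq0$, the image of $\log h$ on a line thus contains no disc of radius larger than $e^{O(1)}$. By Bloch's theorem, $|\partial_x\log h|\leq e^{O(1)}\delta^{-4}$ on the ball of half the radius. Hence $|h|\leq2\eta^2$ on the ball of radius $2\delta^{9/2}$, and Cauchy's estimate gives \eqref{eq:close}.

By the volume bounds of Wirtinger and Lelong, the $\delta^4$-neighborhood of $V_z$ occupies a fraction at most $e^{O(1)}\delta^6$ of a ball of radius $\delta$. Let $(z_i)$ be the points of $O$ on a square grid of mesh $\delta^5$. For $a\in\bC^\kappa$ with $|a|\leq\delta$, call $z_i$ \emph{good} if $\operatorname{dist}(x(z_i)+a,V_{z_i})\geq\delta^4$. By averaging, we can fix $a$ such that all but a fraction $e^{O(1)}\delta^6$ of the $z_i$ are good.

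\smallskip\noindent
\emph{Step 5: local lifts.}
Let $z_i$ be a good point such that the disc $|z-z_i|<2\delta^5$ lies in $O$, and let $\varphi^i$ be the sheet given by \eqref{eq:close}. On this disc, define a holomorphic lift $\Theta^i$ by
\[
\Theta^i(\omega_l)\coloneqq\sum_j\omega_{lj}\Bigl(du_j-\sum_\beta J^i_{\beta j}\,db_\beta\Bigr),\qquad J^i_\beta(z)\coloneqq\partial_{v_\beta}\varphi^i\bigl(y,x(z)+a\bigr).
\]
Apply Proposition~\ref{prop:velocity} to the mark with $x=x(z)+a$, $\varphi=\varphi'=\varphi^i$ and $u=\psi_z(x)$. The point $u$ is within $\Gamma^C\delta$ of $f(z)$. So we may move $(\partial/\partial b_\beta,\dot u)$ to a tangent vector of $\sX$ at $f(z)$, lying over $\partial/\partial b_\beta$ and of length at most $CL$, while changing $\dot u$ by at most $L\Gamma^C\delta$.

By \eqref{eq:close}, $\partial_x\varphi^i$ is within $\Gamma^C\delta$ of the matrix $(D_1u,\dots,D_\kappa u)$ at $g(z)$. By \eqref{eq:velocity} and \eqref{eq:conormal}, the value of $\Theta^i(\omega_l)$ on the moved vector is thus at most $L\Gamma^C\delta$. A unit vector of $W_z$ has coefficients at most $\Gamma^C$ in the basis $(\omega_l)$. It follows that
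\begin{equation}\label{eq:lift-bound}
\|\Theta^i\|\ \leq\ CL.
\end{equation}
Where two discs overlap, use the mark with $\varphi=\varphi^i$ and $\varphi'=\varphi^{i'}$, and compare the two inequalities in \eqref{eq:velocity}. Together with \eqref{eq:close}, they give
\begin{equation}\label{eq:agree}
\|\Theta^i-\Theta^{i'}\|\ \leq\ L\Gamma^C\eta.
\end{equation}

\smallskip\noindent
\emph{Step 6: gluing.}
Let $\Phi$ be the Green potential on $\Delta_{r_2}$ of the curvature of $\cL$. Trivialize $\cL$ by a holomorphic frame of norm $\exp\Phi$. Curvature decreases in subbundles, so the curvature of $\cL$ is at least $-Cf^*\omega_{\mathrm{FS}}$. The form $f^*\omega_{\mathrm{FS}}$ has bounded density, and has mass $O(T^2)$ on $\Delta_{r_2}$. As $\log r=o(T)$, we get $\Phi\geq-T^4$. The curvature of $\cL$ has total variation $O(T^2)$ on this disc. Hence $\Phi\leq T^4$ on $\Delta_1$, and $\Phi$ has mean square $O(T^4)$ on each circle of radius between $r$ and $r_1$.

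Let $(\chi_i)$ be a partition of unity subordinate to the discs of the grid, with gradients $O(\delta^{-5})$. Let $\chi$ be a cutoff function that vanishes within $2\rho$ of $\Sigma$, equals one at distance at least $3\rho$, and has gradient $O(1/\rho)$. On $\Delta_{r_1}$, put
\[
h\coloneqq\chi\sum_{z_i\text{ good}}\chi_i\,\sigma(\Theta^i),
\]
viewed as a tuple of functions. By \eqref{eq:certificate} and \eqref{eq:lift-bound}, $|h|\exp\Phi\leq L^C$ everywhere. The cutoff, the omitted grid points and the differences \eqref{eq:agree} give the three terms in
\[
\int_{\Delta_{r_1}}|\ove\partial h|\ \leq\ L^C\exp(T^4)\Bigl(T^2\rho+r^2e^{O(1)}\delta+r^2\Gamma^C\eta\delta^{-5}\Bigr)\ \leq\ \exp(-T^5/2).
\]
Subtracting the Cauchy transform of $\ove\partial h$, we obtain a holomorphic tuple $\wt h$ on $\Delta_{r_1}$ with
\begin{equation}\label{eq:L1}
\int_{\Delta_{r_1}}|\wt h-h|\ \leq\ \exp(-T^5/3).
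\end{equation}

\smallskip\noindent
\emph{Step 7: Jensen's formula.}
By \eqref{eq:certificate} and \eqref{eq:agree}, $|h|\exp\Phi\geq C^{-1}$ on at least half of $\Delta_1$. By \eqref{eq:L1}, there is a point $\zeta\in\Delta_1$ with $|\wt h(\zeta)|\exp\Phi(\zeta)\geq C^{-1}$. There is also a radius $r'$, with $r\leq r'\leq r(1+T^{-2})$, on whose circle $|\wt h-h|$ has mean at most $\exp(-T^4)$. One has
\[
\log^+\bigl(|\wt h|\exp\Phi\bigr)\ \leq\ C\log L+|\wt h-h|\exp(T^4)+(\Phi-T^4)^+,
\]
so the left side has mean $O(\log T)$ on this circle.

Let $G$ be the Green function of $\Delta_{r'}$. The Poisson--Jensen inequality at $\zeta$ gives
\[
-C\ \leq\ O(\log T)+\int G(\zeta,\cdot)\,c_1(\cL).
\]
By Harnack's inequality, $G(\zeta,z)/G(0,z)$ tends to one uniformly as $|z|\to\infty$. Moreover, $|c_1(\cL)|$ is dominated by the pullback of a K\"ahler form on a model. The integral is therefore $(\deg\cL+o(1))T\leq(-1+o(1))T$. This is a contradiction.
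\end{proof}

\section{Complete intersections}\label{sec:ci}

Let $Y$, $H$ and $d_1,\dots,d_c$ be as in Theorem~\ref{thm:ci}, with all $d_i\geq2$. Put
\[
n\coloneqq\dim Y,\qquad d\coloneqq\max d_i,\qquad\sigma\coloneqq\sum(d_i-1).
\]
Let $B\subseteq\bigoplus H^0(Y,d_iH)$ parametrize smooth complete intersections, and let $\sX\to B$ be the universal family. Fix a very general $F=(F_i)\in B$, with zero locus $X$. We prove that $X$ satisfies $(*)$.

\subsection{The general bound}
Let $\cM_j$ be the kernel of $H^0(Y,jH)\otimes\cO\to\cO(jH)$, and put $\cM\coloneqq\bigoplus\cM_{d_i}$. On $X$ there is an exact sequence
\[
0\longrightarrow\cM\longrightarrow T_{\sX}\longrightarrow T_Y\longrightarrow0.
\]
Condition $(*)$ is automatic for constant maps. Given a nonconstant $g\colon C\to X$, we omit $g^*$ from the notation and divide all degrees by $\deg g^*H$. The slopes of $\cM_1$ are then $-a_1\leq-a_2\leq\dots\leq0$, with $\sum a_i=1$. Multiplication by forms maps a sum of copies of $\cM_1$ to $\cM$, with a trivial bundle as cokernel. Hence $\mu_{\min}(\cM)\geq-a_1$.

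The lines on $Y$ form a family of dimension at most $2n-2$, while $\sum(d_i+1)\geq2n-1$. So $X$ contains no line.

A line bundle quotient $\cL$ of $\cM_1$ defines a family of lines $\ell$ through the points of $g(C)$. The linear forms on $\ell$ constitute a globally generated bundle $\cE$, which is an extension of $\cO(H)$ by $\cL$. Let $0\leq\alpha\leq\beta$ be its slopes, and put $h\coloneqq\alpha+\beta=1+\deg\cL$. The restriction $F_i|_\ell$ is a section of
\[
\cM^\ell_i\coloneqq\operatorname{Sym}^{d_i-1}\cE\otimes\cL,
\]
provided that $F_i$ extends to a form on the ambient projective space. In that case, some restriction is nonzero unless $\ell\not\subseteq Y$. When $Y=\bP^n$ and $H=\cO(1)$, we conclude that
\begin{equation}\label{eq:no-lines}
d\beta+\alpha\geq1,\qquad\text{and in particular}\qquad h\geq1/d,\quad\beta\geq1/(d+1).
\end{equation}
For arbitrary $Y$, we apply the same argument to forms of some degree $d'\geq2$ that cut out $X$ in the ambient projective space, and obtain $h\geq1/d'$. If $a_1>1/2$, then the last Harder--Narasimhan quotient of $\cM_1$ is a line bundle. Hence in all cases
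\begin{equation}\label{eq:a1}
a_1\ \leq\ 1-1/d',
\end{equation}
with $d'=d$ for $(\bP^n,\cO(1))$.

\begin{prop}\label{prop:general}
Condition $(*)$ holds unless $(Y,H)=(\bP^n,\cO(1))$ and $\sigma=2m-1$.
\end{prop}

\begin{proof}
Let $\cY\subseteq T_{\sX}$ have rank greater than $N$. Since $\rk\cM=N-c$, its image in $T_Y$ has rank $c+\rho$ with $1\leq\rho\leq m$, and $\cM/(\cY\cap\cM)$ has rank at most $\rho-1$. Thus
\[
\deg(\cY\cap\cM)\ \leq\ -\sum d_i+(\rho-1)a_1.
\]
The saturation of the image defines a family of $(c+\rho)$-planes, of some Pl\"ucker degree $h'\geq0$. By the Euler sequence, it has degree $c+\rho+1-h'$. Using \eqref{eq:a1}, we obtain
\[
\deg\cY\ \leq\ 2\rho-\sigma-h'-(\rho-1)/d'.
\]
This is at most $-1/d'$ if $\rho<m$ or $\sigma\geq2m$. If $\rho=m$, then $h'=\deg(K_Y+(n+1)H)$. Unless $(Y,H)=(\bP^n,\cO(1))$, the class $K_Y+nH$ is nef \cite{Fuj87}, so $h'\geq1$ and the same bound holds.
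\end{proof}

\subsection{Scrolls of lines}
From now on, $(Y,H)=(\bP^n,\cO(1))$ and $\sigma=2m-1$. Then $m\geq3$ and $K_X=(m-2)H$. We call a subbundle $W\subseteq\cM^*$ on $C$ \emph{admissible} if its slopes are positive and it annihilates the vectors $\lambda\,\partial F/\partial x_j$ for all $\lambda\in\cM_1$ and all $j$. Its \emph{defect} is $\rk W-\deg W$.

\begin{lemma}\label{lem:line}
Let $W$ be admissible, and suppose that it annihilates the ideal of a family of lines $\ell$ as above. Then its defect is at least $\frac32h\rk W$. If $\rk W=m-1$, then its defect is at least $1+\epsilon_0$, where $\epsilon_0>0$ depends only on $X$.
\end{lemma}

\begin{proof}
Put $e=\rk W$. By assumption, $W\subseteq\bigoplus_i(\cM^\ell_i)^*$. If $e=m-1$, then $\sigma=2e+1$, and so $d\leq2e+3-c$.

\smallskip\noindent
\emph{The semistable case.}
If $\alpha=\beta$, then $(\cM_i^\ell)^*$ is semistable of slope $1-(d_i+1)\beta$. The defect is at least $3e\beta=\frac32eh$. Let $e=m-1$. For $c=1$, \eqref{eq:no-lines} leaves no positive slope. For $c\geq2$ one has $3e\geq d+2$, so the defect is at least $1+\beta$, except in multidegree $(5,2)$. In that case $6\beta\geq1$, so $W$ is the whole rank two summand belonging to the quadric. The quadric is then singular along $\ell$, which is impossible.

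\smallskip\noindent
\emph{The unstable case.}
If $\alpha<\beta$, the quotient of $\cE$ of degree $\alpha$ defines a point $p\in\ell$. Filter $\operatorname{Sym}^{d_i-1}\cE$ by the order of vanishing at $p$. This gives the Harder--Narasimhan filtration of $\cM_i^\ell$. Its piece of order $k$ has degree $w_{ik}-1$, where
\[
w_{ik}\coloneqq(k+1)\beta+(d_i-k)\alpha,\qquad0\leq k\leq d_i-1.
\]
The section $F_i|_\ell$ vanishes in the quotient formed by the pieces with $w_{ik}<1$, and $W$ lies in the dual of the sum of these quotients.

An element of $W$ of order zero would give a linear relation among the differentials at $p$ of those $F_i$ that vanish at $p$. All partial intersections of the divisors are transverse, so there is no such element. The orders $k_1,\dots,k_e$ that occur in $W$ are therefore positive, and each value occurs at most $c$ times. With $\tau\coloneqq\sum(k_j+1)$, we obtain
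\begin{equation}\label{eq:defect}
e-\deg W\ \geq\ \tau\beta+e\alpha,\qquad\tau\geq2e+\max\{0,e-c\}.
\end{equation}
This proves the first assertion. Now let $e=m-1$. If $\tau>d$, the defect is at least $1+\beta$ by \eqref{eq:no-lines}.

Suppose that $\tau<d$. Then $e=2$, and there are two possibilities: degree $6$ with orders $\{1,2\}$, or degrees $(5,2)$ with orders $\{1,1\}$. Put $k=2$ in the first case and $k=1$ in the second. In both cases $F(p)=0$. Choose coordinates with $p=[1:0:\dots:0]$ and $\ell=\{x_2=\dots=x_n=0\}$. The $k$-jets at $p$ of the tuples $(\partial F/\partial x_j)|_\ell$ are annihilated by $W$, so they span a space of dimension at most $c$. Since $X$ is smooth, evaluation at $p$ is injective on this space.

Apply this first to $\partial F/\partial x_0$ and then to $\partial F/\partial x_1$. It follows that $F|_\ell$ vanishes to order $k+2$ at $p$, which imposes $4$ and $6$ conditions respectively. The $k$-jets of the remaining derivatives form a square matrix of corank at least two, which imposes $4$ further conditions. The pairs $(p,\ell)$ depend on only $7$ and $9$ parameters respectively. So neither possibility occurs for general $F$.

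Finally, suppose that $\tau=d$. By \eqref{eq:no-lines} and \eqref{eq:defect}, the defect is at least $d\beta+2\alpha\geq1+\alpha$. We may assume that it is less than $1+1/(2d^2)$. Then $w_{ik}<1$ for all $k\leq d-2$. Since $d\geq2e$, only one equation, say $F_1$, has degree $d$. Thus $F_1|_\ell$ vanishes to order $d-1$ at $p$, and the other $F_i$ vanish on $\ell$. In particular $p\in X$, and the direction of $\ell$ in $\bP(T_pX)\cong\bP^{m-1}$ is a common zero of $\sigma-2=2m-3$ Taylor terms of $F$, each of degree at least two.

If these forms have infinitely many common zeros, then at least $m-1$ of them vanish on a positive dimensional component of the zero locus of the preceding ones. Each such vanishing imposes at least three conditions. Since $3(m-1)>m$, this happens at no point of a general $X$. The projective variety of pairs $(p,\ell)$ with the above contact is therefore finite over $X$, and $H$ pulls back to an ample class on it. Hence $h\leq c_1\alpha$ for a constant $c_1$ depending only on $X$. The defect is at least $1+1/(c_1d)$.
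\end{proof}

\subsection{Scrolls of planes}

\begin{prop}\label{prop:admissible}
There is $\epsilon>0$ such that every admissible $W$ of rank at most $m-1$, on any curve, has degree at most $m-2-\epsilon$. Consequently, $X$ satisfies $(*)$.
\end{prop}

\begin{proof}
We first explain the consequence. Let $\cY$ be as in $(*)$, and let $\cN$ be the largest quotient of $T_{\sX}/\cY$ with negative slopes. The vector fields given by the action of $\mathrm{GL}_{n+1}$ on $\sX$ map to zero in $\cN$, and they generate $T_{\bP^n}$. Hence $\cM\to\cN$ is surjective, and $W=\cN^*$ is zero or admissible. Moreover,
\begin{equation}\label{eq:reduce}
\rk W\leq m-1,\qquad\deg\cY\leq\deg W-(m-2).
\end{equation}

\smallskip\noindent
\emph{Step 1: reduction to threefolds.}
Let $b_1\geq\dots\geq b_e$ be the slopes of an admissible $W$. They are at most $a_1\leq1-1/d$, so we may assume that $e=m-1$. We must bound the defect below by a constant greater than one. Put $h=1-a_1\geq a_2$.

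If $b_1>a_2$, the last quotient of $\cM_1$ is a line bundle and defines a family of lines of degree $h$. The part of $W$ with slopes greater than $a_2$ annihilates their ideal. Lemma~\ref{lem:line} thus settles the case $b_e>a_2$. If $b_e\leq a_2$ and $e\geq3$, the defect is at least $(e-1)h+1-a_2\geq1+h$. If $e=2$ and $b_2\leq a_2<b_1$, it is at least $\frac32h+1-a_2\geq1+h/2$ by Lemma~\ref{lem:line}.

There remains the case $m=3$, $e=2$ and $b_1\leq a_2$. Here
\begin{equation}\label{eq:delta}
\delta\coloneqq1-\deg W\ \geq\ 1-2a_2\ \geq\ 0.
\end{equation}
In particular, $(*)$ already holds with $\epsilon=0$, so $X$ has no rational curves. We must bound $\delta$ away from zero, and may assume that $\delta<1/6$. Then $a_3\leq\delta<b_2$. The rank two quotient of $\cM_1$ with slopes $-a_1,-a_2$ defines a family of planes $\Lambda$ of Pl\"ucker degree $1-a_1-a_2\leq\delta$, and $W$ annihilates their ideal.

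Let $\mathbb F$ be the projective scheme of triples $(x,\Lambda,W)$ in which $x\in X\cap\Lambda$ and $W\subseteq\cM_x^*$ is a two dimensional subspace annihilating the ideal of $\Lambda$ and the vectors $\lambda\,\partial F/\partial x_j$. Put $\cD\coloneqq H-\det W$. We show below that $\cD$ is ample on every fiber of the map from $\mathbb F$ to the Grassmannian of planes. Granting this, $c_2\cD+c_3\cO(1)-H$ is nef for some $c_2,c_3>0$, where $\cO(1)$ is the Pl\"ucker class of the planes. Taking degrees on $C$ gives $(c_2+c_3)\delta\geq1$, as required.

\smallskip\noindent
\emph{Step 2: a fixed plane.}
The class $\cD$ is ample on the fibers over $X\cap\Lambda$. Suppose that it is not ample over some integral curve in $X\cap\Lambda$, and let $\wt C$ be the normalization of that curve. Then there are curves in $\mathbb F$, finite over it, on which $\delta$ is arbitrarily small. Let $\cT\coloneqq T_\Lambda(-1)|_{\wt C}$. By Step~1 and \eqref{eq:delta}, $\cT$ is semistable of slope $1/2$. Likewise, the subbundle of $\cM^*|_{\wt C}$ defined by the annihilation conditions has maximal slope $1/2$. Let $W_0$ be a stable subbundle of it with this slope.

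Contraction with a tuple $A$ of forms of degrees $d_i-1$ gives a map $W_0\to\cT$. Each such map is zero or injective, and they are not all zero.

If $W_0$ has rank two, then $W_0\cong\cT$ is stable and the maps are scalars $\gamma(A)$. Let $\lambda,\lambda'$ be independent linear forms on $\Lambda$ that vanish at a point of $\wt C$. For every tuple $A'$ of degrees $d_i-2$, contraction with $A'\lambda\lambda'$ gives
\[
\gamma(A'\lambda)\,\lambda'=\gamma(A'\lambda')\,\lambda.
\]
Hence $\gamma(A'\lambda)=0$. As the point varies, we get $\gamma=0$, a contradiction.

So $W_0$ is a line bundle, whose actual degree is half that of the plane curve. That curve has degree at most $d\leq6$ and positive genus. If its degree is six, then $X$ is a sextic threefold, and the genus is at least four by \cite[Proposition~2.4]{LZ26}. In every case $h^0(W_0)\leq2$.

If two of the maps were linearly independent, then $\cT\cong W_0^{\oplus2}$. The surjection $\cO^{\oplus3}\to\cT$, and with it the map $\wt C\to\Lambda$, would be pulled back through the pencil $|W_0|$. This is impossible, since that map is birational onto a nonrational curve. Thus all the nonzero maps have the same image, and $W_0$ annihilates the ideal of a family of lines with $h=1/2$. By Lemma~\ref{lem:line}, its defect is at least $3/4$. But its defect is $1/2$.
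\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
By Fubini's theorem, we may absorb the divisors with $d_i=1$ into $Y$. A very general fiber then satisfies $(*)$ by Propositions~\ref{prop:general} and~\ref{prop:admissible}, and Theorem~\ref{thm:transfer} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
If $\sigma\leq2m-2$, every complete intersection contains a line \cite{DM98}. If $m=2$ and $\sigma=3$, the smooth ones are K3 surfaces, which contain rational curves \cite{MM83}. In these cases all three conditions fail. Otherwise $K_X=(\sigma-m-1)H$ is ample, and all three hold by Theorem~\ref{thm:ci}. By the real case of Theorem~\ref{thm:transfer}, the real tuples that do not define a smooth hyperbolic complete intersection form a closed cone of measure zero. The integer points of such a cone have density zero.
\end{proof}

\end{document}
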